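\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\pp}{\prec\mathrel{\mkern-5mu}\prec}
\newcommand{\la}{\lessapprox}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Lg}{\mathcal L}
\newcommand{\X}{\mathcal X}
\newcommand{\M}{\mathfrak M}
\newcommand{\Sh}{\mathfrak S_h}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\adj}{adj}

\title{An asymptotic formula for primes of the form $n^2+h$ for almost all $h\le X^{3/10+\eps}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Hardy--Littlewood formula for the number of primes $n^2+h\le X$ holds for almost all $h\le H$ as soon as $H\ge X^{3/10+\eps}$. For $H\ge X^{7/24}$ we obtain a lower bound of the expected order.
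\end{abstract}
\maketitle

\section{Introduction}
Hardy and Littlewood conjectured that for every $h\ge1$
\[
\sum_{n^2+h\le X}\Lambda(n^2+h)\sim \Sh X^{1/2},\qquad \Sh=\prod_p\frac{1-\varrho_h(p)/p}{1-1/p},
\]
where $n\ge1$ and $\varrho_h(k)$ is the number of roots of $x^2+h$ modulo $k$. This is open for every $h$, and one may ask instead for almost all $h\le H$, with $H$ as small as possible. Baier and Zhao \cite{BZ} did this for $H\ge X^{1/2+\eps}$.

For $H=X^{1/2-\nu}$ the integers $n^2+h$ form a thin set. Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} proved the formula in this range with relative error $O(\nu)$, which gives an asymptotic when $\nu=o(1)$. They also obtained a lower bound for $H\ge X^{2/5}$. Their Type II range becomes empty at $H=X^{1/3}$. Our main theorem gives the asymptotic beyond that point.

\begin{theorem}\label{thm:asymp}
Let $\eps,C>0$ and $X^{3/10+\eps}\le H\le X^{1/2}$. With $O_{\eps,C}(H/(\log X)^C)$ exceptions, every $h\le H$ satisfies
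\[
\Big|\sum_{n^2+h\le X}\Lambda(n^2+h)-\Sh X^{1/2}\Big|\le\eps\,\Sh X^{1/2}.
\]
\end{theorem}

\begin{theorem}\label{thm:lower}
Let $C>0$ and $X^{7/24}\le H\le X^{1/2}$. With $O_C(H/(\log X)^C)$ exceptions, every $h\le H$ satisfies
\[
\sum_{n^2+h\le X}\Lambda(n^2+h)\ge0.06\,\Sh X^{1/2}.
\]
\end{theorem}

Our Type II ranges are non-empty for all $H\ge X^{1/4+\eps}$, so Lemma \ref{le:II} detects products of two primes there. This is the range in which Balog \cite{Bal} and Harman \cite{Har83} treated the sum over all $h\le H$. We could not extend Theorem \ref{thm:asymp} that far: below $X^{3/10}$, products of five factors of size $X^{1/5}$ escape all our estimates. The exponent $7/24$ has not been optimized.

\subsection{Sketch of the proof}
Let $H=X^{1/2-\nu}$. We count solutions of $mn=r^2+h$, $n\sim N$, with weights $\alpha_m\beta_n\gamma_h$. Up to small powers of $X$, we treat
\begin{itemize}
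\item Type II sums with $X^\nu<N<X^{1/2-\nu}$, where \cite{GMPP} needs $N<X^{1/4-\nu/2}$;
\item Type II sums with $X^{1/4+\nu}<N<X^{1/2}$;
\item Type $\mathrm I_2$ sums, in which $\alpha$ is a divisor function, with $X^{1/2-\nu}<N<X^{2\nu}$ and $\nu<1/5$.
\end{itemize}

For the first we apply Cauchy--Schwarz in $m$, as in \cite{GMPP}. A discrete Heisenberg group acts on the solutions of $n_im=r_i^2+h_i$, $i=1,2$, and gives cancellation on the minor arcs of $\gamma$. The major arcs lead to the sums of \cite{Bal,Har83}.

For the second we keep $n$, $h$ and $r\bmod n$ outside, as is done for the factorable Type I sums in \cite{GMPP}. This leaves a localized form of the problem of Iwaniec and S\'ark\"ozy \cite{IS} on products near squares.

The third estimate is the most delicate. We cut the solutions into small three-dimensional lattice boxes. On each box $4h$ is the adjugate of an integral ternary quadratic form, and we bound the mean square over all such forms. The way we count repeated forms follows the kernel estimates of Grimmelt and Merikoski \cite{GM}.

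\section{Set-up and arithmetic information}
\subsection{Notations and parameters}
Throughout, $X^{1/4}\le H\le X^{1/2}$, $MN\asymp X$, and
\[
Y=X^{1/2},\qquad J=Y/H,\qquad K=Y/N,\qquad \Theta=H/N,\qquad \Lg=\log X,\qquad z_0=e^{\sqrt\Lg}.
\]
The parameter $\eta>0$ is small, $\delta>0$ is sufficiently small in terms of $\eta$, and $C$ is arbitrarily large. We write $A\pp B$ for $|A|\le X^{o(1)}B$, and $A\la B$ for $A\ll X^{O(\delta)}B$. Errors $O(X^{-C})$ are called negligible and are dropped. The notation $n\sim N$ means $N<n\le2N$. Let $k_\square$ be the largest square dividing $k$. By considering prime powers,
\begin{equation}\label{eq:roots}
\varrho_h(k)\ll\tau(k)(h,k)_\square^{1/2},\qquad\sum_{h\le H}\varrho_h(k)\ll\tau(k)^2H.
\end{equation}

\subsection{Arithmetic information}
Let $\alpha_m$ and $\beta_n$ be supported on $m\asymp M$ and $n\sim N$, and be divisor-bounded, that is, $\ll(\tau\Lg)^{O(1)}$. Let $|\gamma_h|\le1$ be supported on $h\sim H$. Put
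\[
\T(\gamma)=\sum_{m,n}\alpha_m\beta_n\sum_{r\ge1}\gamma_{mn-r^2}.
\]
We call $\alpha$ \emph{balanced} if $\sum_{m\le x}\alpha_me(am/q)\ll_CM\Lg^{-C}$ for all $x$, $a$ and $q\le\Lg^C$. Our goal is the bound
\begin{equation}\label{eq:goal}
\T(\gamma)\ll_CHY\Lg^{-C}.
\end{equation}

\begin{proposition}[First Type II range]\label{pr:a}
If $\alpha$ is balanced and $JX^\eta\le N\le HX^{-\eta}$, then \eqref{eq:goal} holds.
\end{proposition}
\begin{proposition}[Second Type II range]\label{pr:b}
If $\alpha$ is balanced and $JX^{1/4+\eta}\le N\le X^{1/2-\eta}$, then \eqref{eq:goal} holds.
\end{proposition}
\begin{proposition}[Type $\mathrm I_2$ information]\label{pr:c}
Suppose that
\begin{equation}\label{eq:range}
X^{3/10+\eta}\le H\le X^{1/3-\eta},\qquad HX^\eta\le N\le X^{11/20-\eta}H^{-1/2}.
\end{equation}
Let $D_1D_2=M$ with $D_1,D_2\ge K/z_0$. Let $w,\psi$ be smooth and supported in a fixed compact subset of $(0,\infty)$, with $j$-th derivatives $O_j(\Lg^j)$, and let $\int\psi(x)\,dx/x=0$. Then \eqref{eq:goal} holds for $\alpha_m=w(m/M)\sum_{d\mid m}\psi(d/D_1)$.
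\end{proposition}

\section{Preliminaries}
\subsection{Spacing lemmas}
The first two lemmas are the double large sieve \cite[Lemma 2.4]{BI} and \cite[Lemma 1]{FI}.
\begin{lemma}\label{le:dls}
If the reals $x_i$ and $y_j$ lie in intervals of lengths $A$ and $B$, then
\[
\Big|\sum_{i,j}a_ib_je(x_iy_j)\Big|^2\ll(1+AB)\sum_{|x_i-x_{i'}|\le1/B}|a_ia_{i'}|\sum_{|y_j-y_{j'}|\le1/A}|b_jb_{j'}|.
\]
\end{lemma}
\begin{lemma}\label{le:fi}
The number of $\ell,\ell'\sim L$ and $n,n'\sim N$ with $|\ell'/\ell-\sqrt{n/n'}|<\Delta$ is $\ll LN\log(2+LN)+\Delta L^2N^2$.
\end{lemma}
Let $\M(R,H)$ be the set of $\theta$ such that $\|q\theta\|\le R/H$ for some $1\le q\le R$.
\begin{lemma}\label{le:count}
For any $R,H\ge1$, $\epsilon>0$ and $\theta\notin\M(R,H)$,
\[
\#\{1\le u\le U:\|u\theta\|\le\epsilon\}\ll U\epsilon+(U+\epsilon H)/R.
\]
\end{lemma}
\begin{proof}
Consider the points of the lattice $\{(u,u\theta-a)\}$ in $[-U,U]\times[-\epsilon,\epsilon]$. If they span the plane, there are $O(U\epsilon)$ of them. Otherwise those counted are multiples of one point, with first coordinate $q\ge1$, and number at most $\min(U/q,\epsilon/\|q\theta\|)$. Now either $q>R$ or $\|q\theta\|>R/H$.
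\end{proof}

\subsection{The major arcs of $\gamma$}
Let $1\le R\le X^{-\delta}H^{1/5}$ and $\widehat\gamma(\theta)=\sum\gamma_he(-h\theta)$. Fix a smooth $\phi$ with $\one_{[-1,1]}\le\phi\le\one_{[-2,2]}$. For reduced fractions $a/q$ modulo $1$ with $q\le R$, put
\[
f_{a/q}(x)=\int\widehat\gamma\Big(\frac aq+\xi\Big)\phi\Big(\frac{qH\xi}{RX^\delta}\Big)e(\xi x)\,d\xi,\qquad
\gamma^\sharp_h=\sum_{a/q}e\Big(\frac{ah}q\Big)f_{a/q}(h),\qquad\gamma^\flat=\gamma-\gamma^\sharp.
\]
The arcs involved are disjoint and have total length $\la R^2/H$. Therefore
\begin{equation}\label{eq:flat}
\widehat{\gamma^\flat}=0\text{ on }\M(R,H),\qquad\|\gamma^\flat\|_2^2+\sum_{a/q}\|f_{a/q}\|_2^2\ll H,\qquad\|\gamma^\flat\|_\infty\la R.
\end{equation}
Outside $[H/2,3H]$ the functions $f_{a/q}$ and $\gamma^\flat$ are negligible and decay rapidly.

\begin{lemma}\label{le:multiples}
For $t\le R^3$ we have $\sum_{t\mid h}|\gamma^\flat_h|^2\pp H/t$.
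\end{lemma}
\begin{proof}
Write $\widehat{\gamma^\sharp}=\Pi\widehat\gamma$, and let $\gamma^{(j)}$ be the restriction of $\gamma$ to $h\equiv j\pmod t$. The restriction of $(\gamma^{(j)})^\sharp$ to the multiples of $t$ has Fourier transform
\[
\widehat{\gamma^{(j)}}(\theta)\cdot\frac1t\sum_{u\bmod t}e(-uj/t)\Pi(\theta+u/t).
\]
Since $4tR^2X^\delta<H$, the fractions $a/q$ which contribute for a given $\theta$ are congruent modulo $1/t$. So $q_0=q/(q,t)$ is fixed, and there are at most $\tau(t)$ values of $q$. For each, we sum $e(-aj/q)$ over the reduced residues $a$ in one class modulo $q_0$. By M\"obius inversion this sum is at most $\tau(t)(j,t)$ in modulus. Hence the restriction has $\ell^2$ norm $\pp (j,t)t^{-1}(H/t)^{1/2}$, and we sum over $j$.
\end{proof}

\begin{lemma}\label{le:sharp}
If $\alpha$ is balanced and $R\le K$, then
\[
\T(\gamma^\sharp)\ll HY\big(\Lg^{-C}+X^{O(\delta)}(RJ/N+R^2J/H)^{1/2}\big).
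\]
\end{lemma}
\begin{proof}
For each $a/q$ apply Poisson summation in $r$ modulo $q$. This produces frequencies $|\ell|\la JR$ and normalized Gauss sums $G(a,\ell)\ll q^{-1/2}$. In the Fourier integral we replace $\sqrt{mn-h}$ by $\sqrt{mn}-h/(2\sqrt{mn})$, with total error $\la R^4H$. We are left with
\[
\sum_{a/q}\sum_\ell G(a,\ell)\sum_{m,n}\frac{\alpha_m\beta_n}{2\sqrt{mn}}\,e\Big(\frac{amn-\ell\sqrt{mn}}q\Big)\widehat f_{a/q}\Big(\frac{-\ell}{2q\sqrt{mn}}\Big).
\]
For $\ell=0$ we have $\widehat f_{a/q}(0)=\widehat\gamma(a/q)$. The terms with $q>\Lg^B$ give $O(HY\Lg^{O(1)-B/2})$, by Cauchy--Schwarz and the large sieve applied to both factors. The others give $O(HY\Lg^{-C})$, because $\alpha$ is balanced.

Now fix $q$ and $g=(n,q)$, and let $|\ell|\sim L$, with $\ell$ of fixed sign. For $m\equiv c\pmod q$ the coefficient of $\alpha_m$ is $\Omega_c(m)$, where
\[
\Omega_c(x)=\sum_{\ell,n}\beta_n\,\omega_{c,\ell,n}(x)\,e(-\ell\sqrt{xn}/q).
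\]
Here $\omega$ contains the sum over $a$ and a smooth cutoff to $x\asymp M$. It is smooth at the scale $qM/(RX^{O(\delta)})$. With $F_q=\sum_a\|f_{a/q}\|_2^2$, orthogonality in $c$ and Plancherel give
\[
\sum_{c\bmod q}\int|\omega_{c,\ell,n}(x)|^2dx\ll\frac gX\cdot\frac{MqY}LF_q .
\]
The Fourier transform of $\Omega_c$ is negligible beyond $O(LY/(qM))$, so
\[
\sum_{m\equiv c\,(q)}|\Omega_c(m)|^2\ll\frac1q\Big(1+\frac{LY}M\Big)\int|\Omega_c(x)|^2dx.
\]
When we expand the square, only terms with $|\ell'/\ell-\sqrt{n/n'}|\la R/(LY)$ survive. By Lemma \ref{le:fi} and $R\le K$ there are $\la LN/g$ of them. Cauchy--Schwarz in $m$ therefore bounds the square of this part by $\la Y(M+JRY)F_q$. The lemma follows, since $(\sum_qF_q^{1/2})^2\ll RH$.
\end{proof}

\section{Proof of Proposition \ref{pr:a}}
By \eqref{eq:roots}, the terms with $n_\square>X^{\eta/100}$ contribute $\pp HYX^{-\eta/200}$, and we remove them. Take $R=X^{\eta/10}$. Since $H/J\ge X^{2\eta}$, Lemma \ref{le:sharp} disposes of $\gamma^\sharp$. For $\gamma^\flat$, Cauchy--Schwarz in $m$ gives $|\T(\gamma^\flat)|^2\pp M\sum_{n_1,n_2}|\mathcal U(n_1,n_2)|$, where
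\[
\mathcal U(n_1,n_2)=\sum_{m}\sum_{r_1,r_2\ge1}W(m/M)\gamma^\flat_{h_1}\overline{\gamma^\flat_{h_2}},\qquad h_i=n_im-r_i^2,
\]
and $W$ is a smooth majorant. We must save a power of $X$ over $\sum|\mathcal U|\ll NH^2$. The pair $(r_1,r_2)$ lies in a set $\mathcal R\subset\Z^2$ defined by
\[
r_1\ll Y,\qquad r_2-r_1\sqrt{n_2/n_1}\ll1/J,
\]
where we take the implied constants large. Each pair allows $O(\Theta)$ values of $m$. Note that $\Theta=K/J\ge X^\eta$.

\subsection{Exceptional pairs}
We have $\#\mathcal R\ll H$ unless $\mathcal R$ consists of more than $H$ times a large constant multiples of a primitive vector $(u_1,u_2)$. In that case $|n_1u_2^2-n_2u_1^2|<1$, so $n_2/n_1=(u_2/u_1)^2$ and $\#\mathcal R\ll Y/u_1$. The sum of $\#\mathcal R$ over all such pairs $(n_1,n_2)$, including $n_1=n_2$, is $O(NY)$.

Let $\lambda_1\le\lambda_2$ be the successive minima of $\Z^2$ for the norm
\[
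\|(k,p)\|=|k|/K+J\big|p-k\sqrt{n_1n_2}\big|,
\]
so that $\lambda_1\lambda_2\asymp1/\Theta$. If $\lambda_2>X^{-\eta/4}$, then there are $k,p$ with
\[
1\le k\ll JX^{\eta/4},\qquad p\ll kN,\qquad c:=p^2-k^2n_1n_2\ll X^{\eta/4}kN/K.
\]
Given $k$ and $c\neq0$, there are $\pp(N/k)(c,k^2)^{1/2}$ values of $p$. For $c=0$ there are $O(N)$. Hence the number of such pairs $(n_1,n_2)$ is
\[
\pp X^{\eta/2}N^2/\Theta+X^{\eta/4}JN\ll N^2X^{-\eta/2}.
\]
Both kinds of exceptional pair together contribute $\la R^2NH^2X^{-\eta/2}$, which suffices.

\subsection{The Heisenberg action}
For the other pairs, choose a basis $(k_i,p_i)$ of $\Z^2$ with norms $\asymp\lambda_i$ and $k_1p_2-k_2p_1=1$. Consider the following bijections of $\Z^3$:
\begin{align*}
a(m,r_1,r_2)&=(m+2r_1k_1+n_1k_1^2,\ r_1+n_1k_1,\ r_2+p_1),\\
b(m,r_1,r_2)&=(m+2r_2k_2+n_2k_2^2,\ r_1+p_2,\ r_2+n_2k_2),\\
z(m,r_1,r_2)&=(m+1,\ r_1,\ r_2).
\end{align*}
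Then $a$ preserves $h_1$, $b$ preserves $h_2$, and $a^ib^j=z^{2ij}b^ja^i$. So at the point $a^ib^j(m,r_1,r_2)$ we have
\[
h_1=n_1m+u_j,\qquad h_2=n_2(m+2ij)+v_i,
\]
where $u_j,v_i$ do not depend on $m$, and $u_j\equiv-(r_1+jp_2)^2\pmod{n_1}$, $v_i\equiv-(r_2+ip_1)^2\pmod{n_2}$.

Replace $W(m/M)$ by $W(r_1^2/(n_1M))\one_{r_1>0}$, at a total cost $\la R^2NH^3/X$. Substitute $a^ib^j(m,r_1,r_2)$ for $(m,r_1,r_2)$ and average over $1\le i\le I_1=1/\lambda_1$, $1\le j\le I_2=1/\lambda_2$. The base points $(r_1,r_2)$ stay in $\mathcal R$. The weight is a smooth function of $(r_1+in_1k_1+jp_2)/Y$, so Fourier inversion separates $i$ from $j$ at bounded cost.

By Parseval, the sum over $m$ is an integral over $\theta\in[0,1]$ of a function of $j$, times a function of $i$, times $e(2ij\theta)$. These functions have moduli $\Gamma_{n_1}(u_j,\theta)$ and $\Gamma_{n_2}(v_i,\theta)$, where
\[
\Gamma_n(u,\theta)=\Big|\sum_m\gamma^\flat_{nm+u}e(-m\theta)\Big|.
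\]
Put $R_1=R^{1/2}\le I_2$. By Lemmas \ref{le:dls} and \ref{le:count}, and since $I_1I_2\asymp\Theta$, the matrix $(e(2ij\theta))$ has operator norm $\ll\Theta^{1/2}\omega(\theta)$, where
\[
\omega=R_1^{-1/2}+\one_{\M(R_1,\Theta)}.
\]
Two points of $\mathcal R$ with the same $r_1\bmod n_1$ differ by $(n_1k,p)$ with $\|(k,p)\|\ll1$. So each class contains $O(\Theta)$ points, and likewise for $r_2\bmod n_2$. By \eqref{eq:roots} we obtain
\[
\mathcal U(n_1,n_2)\pp X^{\eta/200}\Theta\sum_{n\in\{n_1,n_2\}}\int_0^1\omega(\theta)\sum_{u\bmod n}\Gamma_n(u,\theta)^2d\theta .
\]
The integral equals $\int_0^1\omega(n\theta)|\widehat{\gamma^\flat}(\theta)|^2d\theta$. If $n\theta\in\M(R_1,\Theta)$, then $\|qn\theta\|\le R_1/\Theta$ for some $q\le R_1$. For $\theta\notin\M(R,H)$, Lemma \ref{le:count} and the divisor bound therefore give
\[
\sum_{n\sim N}\omega(n\theta)\pp N\big(R_1^{-1/2}+R_1^2/\Theta+R_1/R\big)\ll NX^{-\eta/40}.
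\]
By \eqref{eq:flat} these pairs contribute $\pp NH^2X^{-\eta/50}$. \qed

\section{Proof of Proposition \ref{pr:b}}
\subsection{Cauchy--Schwarz and Poisson summation}
For $g(k)=nk^2+bk+c\in\Z[k]$ with $n\ge1$, put
\[
v=c-b^2/4n,\qquad S_g=\sum_{k:\,g'(k)>0}\alpha_{g(k)}.
\]
Both are unchanged by integer translations of $k$. Distinct triples $(n,h,\omega\bmod n)$ with $n\mid\omega^2+h$ give distinct translation classes $((nk+\omega)^2+h)/n$, with $v=h/n$. Fix a smooth $W$ with $\one_{[1/2,2]}\le W\le\one_{[1/4,4]}$. By \eqref{eq:roots},
\[
|\T(\gamma)|^2\ll NH\Lg^{O(1)}\mathcal V,\qquad\mathcal V=\sum_{\text{classes }g}W(n/N)W(v/\Theta)|S_g|^2,
\]
and it suffices to show $\mathcal V\ll HM\Lg^{-C}$.

Expand the square and translate so that the two arguments are $0$ and $\kappa\ll K$. There are $\pp NH$ classes, so $\kappa=0$ contributes $\pp HM/K$. For $\kappa\ne0$, the polynomial $g$ is determined by $n$, $m_1=g(0)$ and $m_2=g(\kappa)$, and it is integral exactly when $\kappa\mid m_1-m_2$. With $x_i=\sqrt{m_i-v}$ we have
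\[
x_2-x_1=\kappa\sqrt n,\qquad dn/dv=n/(x_1x_2).
\]
The weight is thus smooth in $n$ at the scale $H/M$. Apply Poisson summation in $n$ and use $v$ as the variable of integration. The terms $\kappa\neq0$ become $N\int W(v/\Theta)\sum_{\kappa}\sum_{|\ell|\le L}E(\kappa,\ell)\,dv$, where $L=X^\delta M/H$, $\Psi(t)=t^2W(t^2)\one_{t>0}$ and
\[
E(\kappa,\ell)=\sum_{m_1\equiv m_2\,(\kappa)}\frac{\alpha_{m_1}\overline{\alpha_{m_2}}}{x_1x_2}\Psi\Big(\frac{x_2-x_1}{\kappa\sqrt N}\Big)e\Big(\frac{\ell(x_2-x_1)^2}{\kappa^2}\Big).
\]
We fix $v$ and prove $\sum_{\kappa,\ell}E\ll M\Lg^{-C}$. By symmetry let $\kappa>0$. The hypothesis says that $K\sqrt Y\le HX^{-\eta}$. In particular $K\le L\le\sqrt M$.

\subsection{The zero frequency}
Each $m_1$ allows $O(Y)$ values of $m_2$, so the terms $\kappa\le K\Lg^{-B}$ give $O(M\Lg^{O(1)-B})$. For larger $\kappa$ we expand $\Psi$ in the functions $e(y(x_2-x_1)/\sqrt M)$, at a cost $\Lg^{O(B)}$ and with $|y|\le\Lg^{B+1}$. Detecting the congruence by additive characters, we are left with
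\[
\Lg^{O(B)}\sum_{q\ll K}\frac1q\sum_{(a,q)=1}\Big|\sum_m\frac{\alpha_m}{\sqrt{m-v}}\,e\Big(\frac{am}q+\frac{y\sqrt{m-v}}{\sqrt M}\Big)\Big|^2.
\]
This is $O(M\Lg^{-C})$, by the large sieve when $q$ exceeds a large power of $\Lg$, and by balancedness otherwise.

\subsection{The non-zero frequencies}
Fix $\kappa$ and let $|\ell|\sim L_0\le L$, with $\ell$ of fixed sign. Split the $\ell$ into \emph{blocks} of at most $\lceil L_0/K\rceil$ consecutive members of a class modulo $\kappa$. There are $O(\min(L_0,K))$ blocks, each of diameter at most $\kappa L_0/K$. A \emph{cell} consists of a block, a class $c\bmod\kappa$ for $m_1,m_2$, and an interval of length $\kappa\sqrt N$ for $x_1$. In a cell, $x_2$ lies in an interval of comparable length. We remove $\Psi$ by Fourier inversion.

If $\ell_0$ is in the block, then $\ell m_2\equiv\ell_0m_2+(\ell-\ell_0)c\pmod{\kappa^2}$. So the sum over a cell is a bilinear form in $(\ell,m_1)$ and $m_2$, with kernel $e(-2\ell x_1x_2/\kappa^2)$. The numbers $2\ell x_1/\kappa^2$ lie in an interval of length $O(L_0\sqrt N/\kappa)$. By Lemma \ref{le:dls} and Cauchy--Schwarz over the cells,
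\[
\sum_{|\ell|\sim L_0}E(\kappa,\ell)\pp M^{-1}(L_0N\mathcal N_1\mathcal N_2)^{1/2}.
\]
Here $\mathcal N_2$ counts blocks together with pairs $m_2\equiv m_2'\pmod\kappa$ such that $m_2-m_2'\ll\kappa K/L_0$. Thus $\mathcal N_2\ll KM$. Next, $\mathcal N_1$ counts $\ell,\ell'$ in a common block and $m_1'=m_1+\kappa j$ with $\ell x_1-\ell'x_1'\ll\kappa/\sqrt N$. This implies
\[
\frac{\ell^2-\ell'^2}\kappa(m_1-v)-\ell'^2j\ll L_0K.
\]
Let $t$ be the greatest common divisor of the two coefficients, so that $t\mid(\ell,\ell')^2$. The integer $m_1(\ell^2-\ell'^2)/\kappa-\ell'^2j$ takes $O(1+L_0K/t)$ values, and each determines $m_1$ modulo $\ell'^2/t$. As $L_0^2\le M$,
\[
\mathcal N_1\ll\sum_{\ell,\ell'}\Big(\frac{M(\ell,\ell')^2}{L_0^2}+\frac{MK}{L_0}\Big)\ll M(L_0+K).
\]
Summing over $L_0$ and $\kappa$, we obtain $\pp KL\sqrt{KN}\la MK\sqrt Y/H\le MX^{-\eta}$. \qed

\section{Proof of Proposition \ref{pr:c}}
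The sequence $\alpha$ is balanced. Indeed, write $m=d_1d_2$, split $d_1,d_2$ into classes modulo $q$, and replace sums by integrals; the integrals vanish. Take $R=X^{1/20}$. By \eqref{eq:range} we have $N\le X^{2/5}$, and Lemma \ref{le:sharp} disposes of $\gamma^\sharp$. It remains to bound
\[
\T(\gamma^\flat)=\sum_n\beta_n\sum_{d_1,d_2,r\ge1}w_0(d_1/D_1,d_2/D_2)\,\gamma^\flat_{nd_1d_2-r^2},
\]
where $w_0$ is smooth with derivatives $\pp1$. By symmetry assume $D=D_1\le D_2$. Put
\[
A=H^{1/2}N^{-1/3},\qquad s_0=Y/D,\qquad y_0=\sqrt H/D,\qquad V=s_0/y_0=Y/\sqrt H.
\]
Then $X^{1/60}\le A\le X^{1/18}$, $D\ge X^{1/10}$ and $\sqrt N\ll s_0\pp N$.

\subsection{Lattice boxes}
For real $s$, let $\Lambda_{n,s}\subset\mathbb R^3$ be the image of $\Z^3$ under
\[
y_1=d_1/D,\qquad y_2=(r-sd_1)/\sqrt H,\qquad y_3=(nd_2-2sr+s^2d_1)D/H.
\]
Its covolume is $\asymp A^{-3}$, and $nd_1d_2-r^2=H(y_1y_3-y_2^2)$. Insert $1=\int\phi_0(y_2)y_1\,ds/y_0$, with $\phi_0\ge0$ a fixed bump function. This gives
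\[
\T(\gamma^\flat)=\sum_n\beta_n\int_{s\asymp s_0}S(n,s)\frac{ds}{y_0},\qquad S(n,s)=\sum_{y\in\Lambda_{n,s}}w_{n,s}(y)\,\gamma^\flat_{H(y_1y_3-y_2^2)},
\]
where $w_{n,s}$ has bounded support and derivatives $\pp1$. We measure pairs $(n,s)$ by $\sum_n\int ds/y_0$. The total measure is $\asymp NV$, and $NVA^3=HY$.

We first remove the lattices with a short vector. Consider $0\ne y\in\Lambda_{n,s}$ with $|y|\le\epsilon\le1/A$.
\begin{itemize}
\item If $|d_1|\sim D'$, where $D'\le\epsilon D$, then $|r|\asymp s_0D'$ and $h=nd_1d_2-r^2\ll\epsilon^2H$. The pair $(r,h)$ determines $(n,d_1,d_2)$ in $\pp1$ ways, and $s$ lies in an interval of length $O(\epsilon\sqrt H/D')$.
\item If $d_1=0$, then $0<|r|\le\epsilon\sqrt H$ and $|nd_2|\asymp s_0|r|$, and $s$ lies in an interval of length $O(\epsilon H/(D|r|))$.
\end{itemize}
So the proportion of $(n,s)$ with first minimum $\lambda_1\le\epsilon$ is
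\[
\pp\epsilon^3A^3+\epsilon\sqrt H/N+\epsilon^2A^3/D.
\]
Always $\lambda_1\ge\min(D^{-1},H^{-1/2})$. Also $\lambda_2\gg H^{-1/2}$, because the integral form $nd_1d_2-r^2$ does not vanish identically on a plane. If $\lambda_1\sim\epsilon$, the sum $S(n,s)$ therefore has $O(A^3+\min(\epsilon^{-2},\sqrt H/\epsilon))$ terms. Summing over dyadic $\epsilon$, the pairs with $\lambda_1\le X^{-\delta}/A$ carry total weight $\pp HYX^{-3\delta}$. Each $h$ carries weight $\pp Y$. By Cauchy--Schwarz in $h$ and \eqref{eq:flat}, these pairs contribute $\pp HYX^{-3\delta/2}$.

For the other pairs take a reduced basis of $\Lambda_{n,s}$, and let $x\in\Z^3$ be the coordinates in this basis. The basis vectors have lengths $A^{-1}X^{O(\delta)}$, and $|x|\le A_1$ with $A_1\la A$. Write $T[x]=x^tTx$. The form $4(nd_1d_2-r^2)$ is the adjugate of
$\left(\begin{smallmatrix}0&2&0\\2&0&0\\0&0&-n\end{smallmatrix}\right)$. Hence
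\[
nd_1d_2-r^2=h_T(x):=\tfrac14(\adj T)[x]
\]
for an integral symmetric matrix $T=T(n,s)$ with $\det T=4n$. Since $\adj\adj T=4nT$, the entries of $T$ are at most $B$, where $B\la(H/A^2)^2/N=N^{1/3}$. We may assume $A_1\ge A$ and $B\ge N^{1/3}$. Expanding $w_{n,s}$ in a Fourier series in $x$, we bound $|S(n,s)|$ by $\la1$ sums
\[
|S_T|,\qquad S_T=\sum_{|x|\le A_1}c_x\gamma^\flat_{h_T(x)},
\]
where $|c_x|\le1$ does not depend on $(n,s)$. We set $\gamma^\flat=0$ at non-integers. Let $\mathfrak n(T)$ be the measure of the pairs $(n,s)$ that give $T$.

\begin{lemma}\label{le:mult}
We have $\sum_T\mathfrak n(T)^2\la NV+V^2$.
\end{lemma}
\begin{lemma}\label{le:var}
Summing over all integral symmetric $T$ with entries at most $B$, we have
\[
\sum_T|S_T|^2\la H^3(A^{-3}+H/N+1/R).
\]
\end{lemma}
These lemmas complete the proof. With Cauchy--Schwarz they bound the square of the remaining sum by
\[
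\la(HY)^2(1+N/V)(A^{-3}+H/N+1/R)\ll(HY)^2X^{-\eta},
\]
since \eqref{eq:range} gives $1+N/V\ll X^{1/20-\eta}$, $A^{-3}\le X^{-1/20}$ and $H/N+H/V\ll X^{-\eta}$.

\subsection{Proof of Lemma \ref{le:mult}}
Identify $(d_1,d_2,r)$ with the matrix
\[
P=\begin{pmatrix}nd_2&r\\r&d_1\end{pmatrix}=\sqrt H\,g_s\begin{pmatrix}y_3&y_2\\y_2&y_1\end{pmatrix}g_s^t,\qquad g_s=\frac1{\sqrt{y_0}}\begin{pmatrix}y_0&s\\0&1\end{pmatrix}.
\]
Suppose that $T(n,s)=T(n',s')$. Then $n=n'$, and the map from one reduced basis to the other preserves both $\det P$ and the lattice of integral $(d_1,d_2,r)$. It is therefore of the form $P\mapsto\pm gPg^t$, with $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ real and $\det g=\pm1$. Integrality gives
\[
a^2,\quad d^2,\quad nc^2,\quad b^2/n,\quad 2cd,\quad 2ab/n,\quad k:=2ad\ \in\ \Z .
\]
Both bases are reduced, so $g_{s'}^{-1}gg_s$ has entries $\la1$. That is,
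\[
a-s'c\la1,\qquad cs+d\la1,\qquad c\la1/y_0,\qquad as+b-s'(cs+d)\la y_0.
\]
Given $g$ and $s$, this confines $s'$ to an interval of length $\la y_0$.

If $cs_0\la1$, then $a^2,d^2,nc^2\la1$ and $b\la s_0\pp N$. The entries $a,c,d$ determine $b$ up to two choices unless $c=0$, in which case $2b/n\in\Z$. So each $n$ admits $\la1$ such $g$, and they contribute $\la NV$.

Otherwise let $|c|\sim c_0$. Then $|a|,|d|\asymp c_0s_0$ and $2<|k|\ll(c_0s_0)^2$. We have
\[
4a^2d^2=k^2,\qquad4(nc^2)(b^2/n)=(k\mp2)^2,\qquad n\mid4(nc^2)d^2.
\]
So $k$ determines $(n,g)$ in $\pp1$ ways. As $s$ lies in an interval of length $\la1/c_0$, the contribution is $\la c_0s_0^2/y_0\la V^2$. \qed

\subsection{Proof of Lemma \ref{le:var}}
For $k\asymp H$ and $u\neq0$, and with $|x|,|x'|\le A_1$ and $T\ll B$, we claim that
\begin{align}
\#\{(T,x,x'):h_T(x)=k,\ x\times x'=0\}&\la N\sqrt H,\label{eq:c1}\\
\#\{(T,x,x'):h_T(x)=k,\ T[x\times x']=u\}&\la N(k,u)_\square^{1/2}.\label{eq:c2}
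\end{align}
Write $x=jx_0$ with $x_0$ primitive. The restriction $F$ of $T$ to the lattice $x_0^\perp\cap\Z^3$ is a binary form of determinant $4k/j^2$. The lattice has covolume $|x_0|$, and $H\ll B^2j^2|x_0|^2\la H$. Hence $j|x_0|=AX^{O(\delta)}$, the form $F$ is definite, and $|F(y)|=B|y|^2X^{O(\delta)}$.

If $\ell$ is the minimum of the lattice, it follows that each equivalence class contains $\la|x_0|/\ell^2$ such forms $F$. Counting $x_0$ by the shortest vector orthogonal to it, we find $\sum_{|x_0|\le A_1/j}|x_0|/\ell^2\la(A/j)^3$. Two matrices with the same $F$ differ by $x_0y^t+yx_0^t$ with $2y\in\Z^3$, so each $F$ arises from $\la(B/|x_0|)^3$ matrices. Thus, for given $j$, each class accounts for $\la N$ pairs $(T,x)$. Also $x_0\times x'$ determines $x'$ in $\la j$ ways.

There are $\pp\sqrt H/j$ classes, which gives \eqref{eq:c1}. By Gauss's correspondence and \eqref{eq:roots}, all the classes together have $\pp(k,u)_\square^{1/2}/j$ representations of $u/j^2$. This gives \eqref{eq:c2}.

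Now insert a smooth majorant $W(T/B)$ and expand the square. By \eqref{eq:c1} and \eqref{eq:flat}, the parallel pairs $x,x'$ contribute $\la NH^{3/2}=H^3A^{-3}$. For the others, $u=T[x\times x']$ satisfies $0<|u|\le U$, where we may take $H^2/N\le U\la H^2/N$. We use the identity
\[
\adj(T+\lambda xx^t)[y]=(\adj T)[y]+\lambda T[x\times y].
\]
It shows that $T\mapsto T+4\lambda x'x'^t+4\lambda'xx^t$ fixes $u$, adds $\lambda u$ to $h_T(x)$, and adds $\lambda'u$ to $h_T(x')$. Average smoothly over $|\lambda|,|\lambda'|\le L$, where
\[
L=\min\big(B/A_1^2,\ H/(10U)\big),\qquad 1/L\la H/N.
\]
Expand $W$ in a Fourier series in $(\lambda/L,\lambda'/L)$, and use $|ab|\le|a|^2+|b|^2$ and \eqref{eq:c2}. The contribution is
\[
\la N\sum_{g\ge1}g\sum_{0<|u|\le U/g^2}\sum_{k}\Big|\frac1L\sum_\lambda\phi_1(\lambda/L)\gamma^\flat_{g^2(k+\lambda u)}\Big|^2,
\]
for some $\phi_1$ supported in $[-1,1]$ with $j$-th derivative $O_j(X^{j\delta})$.

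If $g^2\le R$, the Fourier transform of $k\mapsto\gamma^\flat_{g^2k}$ vanishes on $\M(R/g^2,H/g^2)$. By Parseval and Lemmas \ref{le:count} and \ref{le:multiples}, the sum over $u$ and $k$ is
\[
\la\frac U{g^2}\Big(\frac1L+\frac{g^2}R\Big)\frac H{g^2}.
\]
If $R<g^2\le R^3$, it is $\pp UH/g^4$ by Lemma \ref{le:multiples}. If $g^2>R^3$, it is $\la R^2UH/g^4$ by \eqref{eq:flat}. Summing over $g$ gives $\la NUH(1/L+1/R)$, and $NUH\la H^3$. \qed

\section{Harman's sieve preliminaries}
Fix $\nu\in[1/6,1/4)$ and assume $H\ge X^{1/2-\nu-o(1)}$. Put
\[
\mathcal W=[X^\nu,X^{1/2-\nu}]\cup[X^{1/4+\nu},X^{3/4-\nu}],\qquad Z=X^{1/2-2\nu}.
\]
Call $n$ \emph{free} if it has no divisor in $\mathcal W$. The endpoints of both intervals have ratio $Z$. So a divisor of a free number cannot cross either interval when it is multiplied or divided by primes below $Z$. Let $P(z)=\prod_{p<z}p$, $\rho_z(n)=\one_{(n,P(z))=1}$ and $V_z=\prod_{p<z}(1-1/p)$.

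Fix a smooth $f\ge0$, not identically zero, with compact support in $(0,\infty)$. Put $\X=\int_0^\infty f(r^2/X)\,dr$ and
\[
\A_h(\phi)=\sum_{r\ge1}f\Big(\frac{r^2+h}X\Big)\phi(r^2+h),\qquad\B(\phi)=\sum_nf\Big(\frac nX\Big)\frac{\phi(n)}{2\sqrt n}.
\]
\emph{Almost all} now means all but $O_C(H\Lg^{-C})$ values of $h\le H$, for every $C$. Let $\|\phi\|$ be the infimum of the $\epsilon$ such that
\[
|\A_h(\phi)-\Sh\B(\phi)|\le\epsilon\,\Sh\X/\Lg\quad\text{for almost all }h.
\]
This is a seminorm, and
\begin{equation}\label{eq:sandwich}
|\phi|\le\phi'\quad\Longrightarrow\quad\|\phi\|\le\|\phi'\|+2\limsup\B(\phi')\Lg/\X.
\end{equation}
We apply the propositions on dyadic ranges of $h\ge H\Lg^{-C}$, removing $f$ by Mellin inversion and choosing $\gamma_h$ to match signs.

\subsection{Regular $h$}
Let $\chi_h=(\frac{-4h}\cdot)$, so that $\varrho_h(p)=1+\chi_h(p)$. Call $h$ \emph{regular} if $h_\square\le z_0$ and $L(s,\chi_h)\ne0$ for $\Re s\ge0.99$, $|\Im s|\le H$. Almost all $h$ are regular, by the zero-density estimate \cite[Theorem 12.2]{Mon}
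\[
\sum_{q\le Q}\sideset{}{^*}\sum_{\chi\bmod q}N(\sigma,T,\chi)\ll(Q^2T)^{2(1-\sigma)/\sigma}(\log QT)^{14}\qquad(\sigma\ge4/5).
\]
From now on $h$ is regular, so $\varrho_h\pp1$. The explicit formula, together with Siegel--Walfisz for $y>\exp(H^{1/10})$, gives
\begin{equation}\label{eq:reg}
\sum_{z_0\le p<y}\frac{\chi_h(p)}p=o(1)\quad\text{uniformly in }y.
\end{equation}
Hence $\Sh\gg1/\Lg$, and $\prod_{p<z}(1-\varrho_h(p)/p)=(1+o(1))\Sh V_z$ for $z\ge z_0$. Prime powers $p^j\ll X$ with $j\ge2$ have $\pp Y$ representations $r^2+h$ in total, so they may be ignored.

Fix a smooth $\psi\ge0$ with compact support in $(0,\infty)$ and $\sum_j\psi(x/2^j)=1$. We have $L(s,\chi_h)\pp|s|$ on $\Re s=0.995$, so a contour shift gives
\begin{equation}\label{eq:mean}
\sum_d\psi\Big(\frac dD\Big)\frac{\varrho_h(nd)}{nd}=\mathfrak m_h(n)\log2+O\Big(\frac{X^{-1/5000}}n\Big)\qquad(D\ge X^{1/20},\ n\le X).
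\end{equation}
Here $\mathfrak m_h(n)$ is the residue at $s=0$ of $\sum_d\varrho_h(nd)(nd)^{-1}d^{-s}$. With $E_p=\sum_{j\ge0}\varrho_h(p^j)p^{-j}$, we have $\mathfrak m_h(1)=\prod_p(1-1/p)E_p$. The ratio $\mathfrak m_h(n)/\mathfrak m_h(1)$ is multiplicative, and equals $E_p^{-1}\sum_{j\ge i}\varrho_h(p^j)p^{-j}$ at $n=p^i$.

\subsection{Type I and Type $\mathrm I_2$ sums with a small sieve}
Let $\delta_0>0$ be small and fixed, let $z_0\le z\le X^{\delta_0}$, and put $\sigma=\delta_0\Lg/\log z$. We use the fundamental lemma of the sieve \cite[Chapter 6]{IK} with level $X^{\delta_0}$ and weights independent of $h$. Since $\A_h(\one_{k\mid\cdot})=\X\varrho_h(k)/k+O(\varrho_h(k))$, it gives
\begin{equation}\label{eq:I}
\A_h(\xi*\rho_z)=\big(1+O(e^{-\sigma})+o(1)\big)\Sh\X V_z\sum_u\xi(u)\frac{\varrho_h(u)}u+O(YX^{-\delta_0/2}),
\end{equation}
provided that $0\le\xi\pp1$ is supported on $u\le X^{1/2-2\delta_0}$ with $\rho_z(u)=1$.

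For small levels in the Type $\mathrm I_2$ sums we import \cite[Theorem 1.4]{GM}, in the form \cite[Theorem 6.1]{GMPP}. It contains the following. Let $h\le Y$, $N\le Y^{1/2}$ and $N\le D\le X$. Let $\psi_1,\psi_2$ be smooth, with derivatives $\pp1$ and support in a fixed compact subset of $(0,\infty)$. Then
\begin{equation}\label{eq:GM}
\sum_{n\le N}\Big|\sum_{k\equiv0\,(n)}\psi_1\Big(\frac kD\Big)\Big(\sum_{k\mid r^2+h}\psi_2\Big(\frac rY\Big)-\frac{\varrho_h(k)}kY\int\psi_2\Big)\Big|\pp h_\square N^{1/4}Y^{7/8}.
\end{equation}

\begin{lemma}\label{le:I2}
Let $z=X^\zeta$ with $\zeta\le\delta_0\le10^{-5}$. Let $\xi(u,D)\ge0$ be supported on $\rho_z(u)=1$ and on finitely many $D$ with $X^{1/11}\le D\ll Y$, and let $\sum_D\xi(u,D)\ll\Lg$. Suppose that for each $u$ in the support, either $u\le X^{0.209}$, or \eqref{eq:range} holds for all $N\in[u,uX^{2\delta_0}]$. Put
\[
\phi(n)=\sum_D\sum_{n=ud_1d_2}\xi(u,D)\psi(d_1/D)\rho_z(d_1d_2).
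\]
Then for almost all $h$
\[
\A_h(\phi)=(1+O(e^{-\sigma}))\Sh\X V_z^2\log2\sum_{u,D}\xi(u,D)\frac{\varrho_h(u)}u+o(\Sh\X/\Lg).
\]
\end{lemma}
\begin{proof}
For square-free $t$ we have
\[
\one_{t\mid d_1d_2}=\sum_{[t_1,t_2]=t}\mu(t)\mu(t_1)\mu(t_2)\one_{t_1\mid d_1}\one_{t_2\mid d_2}.
\]
After the sieve weights are inserted, we therefore meet the sums
\[
A_h(n,D')=\sum_d\psi(d/D')\A_h(\one_{nd\mid\cdot}),\qquad n=ut_1t_2,\quad D'=D/t_1,
\]
with divisor-bounded coefficients independent of $h$. We claim that, for almost all $h$, they may be replaced by $\X\mathfrak m_h(n)\log2$ with total error $O(Y\Lg^{-10})$.

For $n\le X^{0.21}$ this follows from \eqref{eq:GM} and \eqref{eq:mean}, after separating variables by Mellin inversion. For $n\sim N$ as in \eqref{eq:range} and $D'\le K/z_0$, it follows from the trivial evaluation of $\A_h(\one_{nd\mid\cdot})$, with \eqref{eq:roots} and \eqref{eq:mean}. For larger $D'$, the difference $A_h(n,D')-A_h(n,K/z_0)$ is the integral against $dD_1/D_1$ of sums with the weight $-x\psi'(x)$, $x=d/D_1$. Proposition \ref{pr:c} applies to these. This proves the claim.

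The resulting sieve density is multiplicative, with $1-g(p)=(1-\varrho_h(p)/p)/E_p$. Thus $g(p)\ll1/p$ and $1-g(p)\gg1$. Moreover $\mathfrak m_h(u)=\mathfrak m_h(1)(\varrho_h(u)+o(1))/u$, and by \eqref{eq:reg}
\[
\mathfrak m_h(1)\prod_{p<z}(1-g(p))=(1+o(1))\Sh V_z^2 .
\]
The fundamental lemma completes the proof.
\end{proof}

The analogues of \eqref{eq:I} and Lemma \ref{le:I2} for $\B$ hold with $\Sh$ and $\varrho_h$ replaced by $1$, directly by the fundamental lemma.

\begin{lemma}\label{le:narrow}
Let $0<t<1$. Let $\phi\ll1$ be supported on integers that have no prime factor below $X^\zeta$ and have a divisor in $[X^{t-\eta},X^{t+\eta}]$. Then $\|\phi\|\ll_{t,\zeta}\eta$ for small $\eta$.
\end{lemma}
\begin{proof}
Passing to complementary divisors, we may assume that $t\le1/2$ and that the divisor is $O(Y)$. We may also decrease $\zeta$. Now use \eqref{eq:I} and \eqref{eq:reg} if $t<1/2$, and Lemma \ref{le:I2} with $u=1$ if $t=1/2$.
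\end{proof}

\subsection{Type II sums}
Call a function \emph{tame} if it is a finite linear combination of indicators of sets of the following kind. The set consists of the products $p_1\cdots p_k$ with $X^\zeta\le p_1\le\dots\le p_k$ whose exponents $x_i=\log p_i/\Lg$ satisfy finitely many fixed linear inequalities, none of which has the boundary $\sum x_i=1$. By \eqref{eq:reg}, for tame $\xi$ we have $\sum_{u\le X}\xi(u)(\varrho_h(u)-1)/u=o(1)$.

\begin{lemma}\label{le:II}
If $\phi$ is tame and vanishes on free integers, then $\|\phi\|=0$.
\end{lemma}
\begin{proof}
First consider $\phi_1(n)=\sum_{n=p_1\cdots p_k}\prod_i\psi_i(x_i)$, with smooth $\psi_i\ge0$ supported away from $0$. Suppose that on the support a fixed subsum of the $x_i$ lies in $[\nu+\eta,1/2-\nu-\eta]$ or in $[1/4+\nu+\eta,1/2-\eta]$. Write $\phi_1=\beta*\alpha$, where $\beta$ collects the primes in this subsum. By Siegel--Walfisz,
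\[
\sum_{m\le x}\alpha_me(am/q)=\frac{\mu(q)}{\varphi(q)}\int_1^xg(t)\,dt+O(x\Lg^{-C})\qquad((a,q)=1,\ q\le\Lg^C).
\]
Here $g(t)=\Lg^{-1}G(\log t/\Lg)$, and $G$ is the convolution of the relevant functions $\psi_i(x)/x$. By the fundamental lemma, $\tilde\alpha=g\rho_{z_0}/V_{z_0}$ satisfies the same formula. So $\alpha-\tilde\alpha$ is balanced on dyadic ranges, and Propositions \ref{pr:a} and \ref{pr:b} let us replace $\alpha$ by $\tilde\alpha$. Then \eqref{eq:I} and \eqref{eq:reg} show that $\|\phi_1\|=0$.

Now let $\phi$ be as in the lemma. Consider its part supported on integers with a divisor whose exponent lies in one of the two intervals above, with $2\eta$ in place of $\eta$. By a smooth partition of unity of small mesh, this part lies between two linear combinations of functions $\phi_1$. By the prime number theorem, the difference of these combinations has $\B$-mass an arbitrarily small multiple of $\X/\Lg$. So this part has seminorm $0$, by \eqref{eq:sandwich}. The rest has seminorm $O(\eta)$ by Lemma \ref{le:narrow}, and we let $\eta\to0$.
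\end{proof}

\subsection{Fundamental lemmas}
For $z=X^\zeta<Z$ we use the identity
\begin{equation}\label{eq:legendre}
\rho_Z(d)=\sum_{\substack{d=sd'\\ s\mid P(Z)/P(z)}}\mu(s)\rho_z(d').
\end{equation}

\begin{lemma}\label{le:F1}
If $\xi$ is tame and supported on $u\le X^{3/4-\nu}$, then $\|\xi*\rho_Z\|=0$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:legendre}. The terms with $us\ge X^{1/4+\nu}$ form a tame function that vanishes on free integers. To the others we apply \eqref{eq:I}, separating the two signs. As $\sum1/s\ll1/\zeta$, this gives $\|\xi*\rho_Z\|\ll\zeta^{-2}e^{-\delta_0/\zeta}$. Let $\zeta\to0$.
\end{proof}

\begin{lemma}\label{le:F2}
Suppose that either $\nu=1/6$, or $1/6<\nu<1/5$ and $H=X^{1/2-\nu+o(1)}$. Let
\[
\phi(n)=\sum_{n=ud_1d_2}\xi(u,d_1)\rho_Z(d_1d_2),
\]
where $\xi(u,d_1)$ is defined like a tame function of $u$, but with $\log d_1/\Lg$ as an extra variable in the inequalities. Suppose that whenever $n\asymp X$ is free, $\xi(u,d_1)\ne0$ and $s_i\mid(d_i,P(Z))$, we have
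\[
us_1s_2\ll X^{2\nu},\qquad X^{1/10}\le d_1/s_1\le X^{1/2}.
\]
Then $\|\phi\|=0$.
\end{lemma}
\begin{proof}
Apply \eqref{eq:legendre} to $d_1$ and $d_2$, and put $u'=us_1s_2$. Keep the terms with $X^{1/10}\le d_1'\le X^{1/2}$ and either
\[
u'<X^\nu\qquad\text{or}\qquad X^{1/2-\nu+2\eta}\le u'\le X^{2\nu+\eta}.
\]
The other terms have seminorm $O_\zeta(\eta)$, by the hypothesis and Lemmas \ref{le:narrow} and \ref{le:II}. The second range is empty if $\nu=1/6$. Otherwise it satisfies \eqref{eq:range} with room to spare, since $2\nu<3/10+\nu/2$.

For fixed $u,s_1,s_2$, the weight on $d_1'$ is a step function of $\log d_1'/\Lg$. We bound it above and below by sums of weights $\psi(d_1'/2^j)$, which differ in $O(1)$ terms. Separating signs, Lemma \ref{le:I2} and \eqref{eq:reg} show that the terms kept have seminorm $O(\zeta^{-3}e^{-\delta_0/\zeta})$. Let $\eta\to0$ and then $\zeta\to0$.
\end{proof}

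\section{Proof of Theorem \ref{thm:asymp}}
Passing to a subsequence of $X$, we may assume that $\log H/\Lg$ converges. We can then choose $\nu$ as in Lemma \ref{le:F2}. We show that $\|\one_{\mathbb P}\|=0$. Up to prime powers, Linnik's identity gives
\[
\one_{\mathbb P}(n)=\sum_{k\ll1}\frac{(-1)^{k-1}}k\sum_{\substack{n=n_1\cdots n_k\\ n_i\ge Z}}\rho_Z(n_1)\cdots\rho_Z(n_k).
\]
By Lemma \ref{le:II} we may alter this by tame functions that vanish on free integers. For free $n$, each $n_i$ is of one of three kinds:
\[
\text{\emph{small}: }[Z,X^\nu),\qquad\text{\emph{large}: }(X^{1/2-\nu},X^{1/4+\nu}),\qquad\text{\emph{huge}: above }X^{3/4-\nu}.
\]
We fix $k$ and the kind of each factor. By Lemma \ref{le:narrow}, the size condition on one factor $n_i$ may be imposed on $X/\prod_{j\ne i}n_j$ instead. We do this for the variable that is to be left unrestricted.

\textbf{A huge factor.} Lemma \ref{le:F1} applies.

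\textbf{At least two large factors.} Call two of them $d_1,d_2$, and let $u$ be the product of the other factors. If $n$ is free, then $d_i/s_i>X^{1/2-\nu}$, so $us_1s_2\ll X^{2\nu}$. Lemma \ref{le:F2} applies.

\textbf{The remaining case.} Let $n$ be free. Since $\nu<1/5$, any two small factors have product at least $X^\nu$, and hence above $X^{1/2-\nu}$. Any three then have product above $X^{3/4-3\nu/2}\ge X^{1/4+\nu}$, and hence above $X^{3/4-\nu}$. If there were four, their complementary divisor would be $O(X^{4\nu/3})$, and hence below $X^\nu$. This would give $n<X^{5\nu}$, which is false. So there are at most three small factors.

As $1/4+3\nu<1$, the only possibility is three small factors $n_1,n_2,n_3$ and one large factor $n_4$. Take $u=n_1n_2$, $d_1=n_3$ and $d_2=n_4$. If $n$ is free, then $n_1s_1s_2<X^\nu$. Therefore
\[
us_1s_2<X^{2\nu},\qquad d_1/s_1>n_1n_3X^{-\nu}>X^{1/2-2\nu}\ge X^{1/10},
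\]
and Lemma \ref{le:F2} applies again.

This proves $\|\one_{\mathbb P}\|=0$ for every $f$. For regular $h$ and fixed $\epsilon>0$, the upper bound sieve shows that there are $O(\epsilon\Sh Y/\Lg)$ primes $r^2+h$ with $r\le\epsilon Y$. The theorem follows on approximating $\one_{[\epsilon^2,1]}$ from above and below by functions $f$. \qed

\section{Proof of Theorem \ref{thm:lower}}
Take $\nu=5/24$ and measure sizes as powers of $X^{1/24}$. Then $Z$ has size $2$, and $\mathcal W$ becomes $[5,7]\cup[11,13]$. Up to a function covered by Lemma \ref{le:II}, $\one_{\mathbb P}(n)$ equals $\rho_{X^{11/24}}(n)$. By Buchstab's identity the latter is
\[
\rho_Z(n)-\sum_{p_1\mid n}\rho_Z\Big(\frac n{p_1}\Big)+\sum_{p_1p_2\mid n}\rho_{p_2}\Big(\frac n{p_1p_2}\Big),
\]
where $p_i$ has size $x_i$ and $2\le x_2<x_1<11$. Where $x_1+2x_2\le13$ we apply Buchstab's identity twice more. Lemma \ref{le:F1} covers the resulting sums with $\rho_Z$. What remains is non-negative, and involves $k=2$ or $k=4$ primes $p_i$. Lemma \ref{le:II} covers the parts in which a subsum of the $x_i$ lies in $[5,7]\cup[11,13]$, and we discard the rest.

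By the prime number theorem, discarding a region loses the proportion
\[
24\int\omega\Big(\frac{24-x_1-\dots-x_k}{x_k}\Big)\frac{dx_1\cdots dx_k}{x_1\cdots x_{k-1}x_k^2}
\]
of the main term, where $\omega$ is Buchstab's function. In all regions below except the first, its argument is at least $8/5$, so $24\omega\le15$.

For $k=2$ we have $x_1+2x_2>13$, and there are four regions.
\begin{itemize}
\item $x_2>7$. The cofactor is a prime, and $(x_1,x_2)$ lies in the triangle with vertices $(7,7)$, $(10,7)$, $(8,8)$. The loss is at most $\frac32\cdot\frac{24}{490}<0.074$.
\item $x_2<5$ and $x_1+x_2>13$. The loss is at most
\[
15\int_2^5\log\frac{11}{13-x}\,\frac{dx}{x^2}=15\Big(\frac1{13}\log\frac{55}{16}-\frac15\log\frac{11}8\Big)<0.470.
\]
\item $x_1>7$ and $x_1+x_2<11$. The loss is at most
\[
15\int_2^4\log\frac{11-x}{\max(7,13-2x)}\,\frac{dx}{x^2}=15\Big(\frac2{13}\log\frac{27}{14}-\frac1{11}\log\frac{18}7\Big)<0.228.
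\]
\item $x_1<5$. This is a triangle of area $1/3$ on which $x_1x_2^2\ge80$. The loss is below $0.063$.
\end{itemize}

For $k=4$ we have $2\le x_4<x_3<x_2<x_1$ and $x_1+x_2+x_3\le13$. Avoiding $\mathcal W$ forces $x_1+x_2+x_3<11$, and then $x_1<5$. There are two regions.
\begin{itemize}
\item $\sum x_i<11$. The volume is $3^4/24^2$ and the denominator is at least $32$. The loss is below $0.066$.
\item $\sum x_i>13$. The volume is at most
\[
\frac1{36}\int_2^\infty\big((11-3t)_+^3-(13-4t)_+^3\big)\,dt=\frac{625}{1728},
\]
and the denominator is at least $160$. The loss is below $0.034$.
\end{itemize}

The losses sum to less than $0.935$. Hence $\A_h(\one_{\mathbb P})\ge0.064\,\Sh\X/\Lg$ for almost all $h$, and we take $f\le\one_{[0,1]}$ close to $\one_{[0,1]}$. \qed

\begin{thebibliography}{99}
\bibitem{BZ} S. Baier and L. Zhao, On primes in quadratic progressions, \emph{Int. J. Number Theory} 5 (2009), 1017--1035.
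\bibitem{Bal} A. Balog, On the fractional part of $p^\theta$, \emph{Arch. Math.} 40 (1983), 434--440.
\bibitem{BI} E. Bombieri and H. Iwaniec, On the order of $\zeta(\frac12+it)$, \emph{Ann. Scuola Norm. Sup. Pisa} 13 (1986), 449--472.
\bibitem{FI} \'E. Fouvry and H. Iwaniec, Exponential sums with monomials, \emph{J. Number Theory} 33 (1989), 311--333.
\bibitem{GM} L. Grimmelt and J. Merikoski, On the greatest prime factor and uniform equidistribution of quadratic polynomials, arXiv:2505.00493.
\bibitem{GMPP} L. Grimmelt, J. Merikoski, M. Pandey and A. Pascadi, Primes and the M\"obius function over quadratic polynomials, arXiv:2610.41356.
\bibitem{Har83} G. Harman, On the distribution of $\sqrt p$ modulo one, \emph{Mathematika} 30 (1983), 104--116.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem{IS} H. Iwaniec and A. S\'ark\"ozy, On a multiplicative hybrid problem, \emph{J. Number Theory} 26 (1987), 89--95.
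\bibitem{Mon} H. L. Montgomery, \emph{Topics in Multiplicative Number Theory}, Lecture Notes in Math. 227, Springer, 1971.
\end{thebibliography}
\end{document}
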